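\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{C}P^1}
\def\Lcal{\mathcal{L}}
\def\Ocal{\mathcal{O}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.--}}
\newcommand{\fast}[1]{[\![#1]\!]}

\title{Isometric Lagrangian Surfaces and the Exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical H\"older exponent of the Nash--Kuiper theorem for Lagrangian surfaces of $\C^2$. For every $\alpha<2/3$, a strictly short Lagrangian immersion or embedding of a closed oriented Riemannian surface can be corrugated into an isometric Lagrangian one of class $C^{1,\alpha}$. For $\alpha>2/3$, the Gauss map of such a surface obeys the Theorema Egregium, in the form of a degree formula. It follows that, for every smooth metric, the $C^{1,\alpha}$ isometric Lagrangian immersions are dense among the $C^1$ ones if $\alpha<2/3$, and nowhere dense if $\alpha>2/3$. The construction repeats one pattern along two alternating directions.
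\end{abstract}

\section*{General introduction}

\para{Context and motivation} Nash and Kuiper showed that strictly short immersions of positive codimension can be deformed into $C^1$ isometric ones \cite{Nash,Kuiper}. Theilli\`ere \cite{Th} carried out this deformation among totally real maps, by means of her Corrugation Process. She found that the Maslov argument of the limit resembles a Weierstrass function, which echoes the fractal behavior of the flat torus of \cite{BJLT}. Two questions follow. Can the open condition of being totally real be replaced by the closed condition of being Lagrangian? And how regular can such a Weierstrass-like Gauss map be before flexibility is lost? We answer both for surfaces.

\para{The H\"older threshold} For surfaces of $\R^3$, the second question is the problem of Borisov and Gromov. Flexibility holds in $C^{1,\alpha}$ for $\alpha<1/7$ \cite{CDS}, for $\alpha<1/5$ \cite{DIS,CS} and, locally, for $\alpha<1/3$ \cite{CHI}; see \cite{Inauen} for higher dimensions. Positively curved surfaces are rigid for $\alpha>2/3$ \cite{Borisov,CDS}. The value $1/2$ has been proposed as the threshold \cite{Gromov17}, and it is critical for some boundary value problems in high codimension \cite{DI,CI}. In $\R^4$ without further constraint, discs are flexible for all $\alpha<1$ \cite{Lewicka}, and a recent preprint gives smooth isometric immersions of all closed surfaces \cite{OAI}.

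\para{The Lagrangian constraint} A Lagrangian surface of $\C^2$ is locally described by one function, as is a surface of $\R^3$. The isometric problem is therefore determined in both cases. Moore and Morvan solved it locally by Cartan--K\"ahler theory \cite{MM}. D'Ambra and Loi proved a symplectic version of the $C^1$ theorem \cite{DL}. As reported in \cite{IL}, Ried adapted the scheme of \cite{CDS} to constrained isometric maps into contact manifolds. We show that for Lagrangian surfaces the flexible range and the rigid range meet, and that they meet at Borisov's exponent $2/3$. We know of no other Nash--Kuiper theorem for closed surfaces with smooth metrics in which an exponent less than $1$ has been shown to be optimal.

\para{Where the exponent comes from} Stack corrugations of slopes $A_j=\sigma^{-aj}$ and frequencies $\sigma^j$, along two orthogonal directions in turn. In $\R^3$, the $j$-th corrugation crosses the previous one at the price of a metric error $A_jA_{j-1}\sigma^{-1}$. The next corrugation absorbs this error if it is smaller than $A_{j+1}^2$, that is, if $a<1/3$. A Lagrangian corrugation along $e$ moves the surface mainly along the normal $Je$. Two consecutive corrugations thus use orthogonal normals, and only the small transverse components imposed by the Lagrangian condition interact. The error drops to $A_jA_{j-1}\sigma^{-2}$, and the condition becomes $a<2/3$.

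\section*{Presentation of the results}

\para{Framework} We write $h=\langle\cdot,\cdot\rangle$ for the Euclidean metric of $\C^m$, $J$ for multiplication by $i$, and $\omega=\langle J\cdot,\cdot\rangle$. The Liouville form is $\Lambda_x=\frac12\omega(x,\cdot)$. An immersion $f:M^m\to\C^m$ is \emph{Lagrangian} if $f^*\omega=0$. Its \emph{Liouville class} is then the cohomology class of $f^*\Lambda$. Given a metric $g$ on $M$, the \emph{isometric defect} is $\Delta(f)=g-f^*h$, and $f$ is \emph{strictly short} if $\Delta(f)$ is positive definite. Manifolds are connected, metrics are smooth, and $\|\cdot\|$ is the supremum norm defined by $g$.

\para{Main result} The flexible half is the following.

\begin{thm}\label{th1}
Let $(M,g)$ be a closed oriented Riemannian surface and $f_0:M\to\C^2$ a smooth strictly short Lagrangian immersion (resp. embedding). For every $\alpha<2/3$ and $\epsilon>0$ there is an isometric Lagrangian immersion (resp. embedding) $f_\infty$ of class $C^{1,\alpha}$, with the Liouville class of $f_0$, such that
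\[
\|f_\infty-f_0\|\le\epsilon,\qquad \|df_\infty-df_0\|\le C\,\|\Delta(f_0)\|^{1/2}.
\]
The constant $C$ is absolute.
\end{thm}

Every closed oriented surface has a Lagrangian immersion in $\C^2$, by the Gromov--Lees theorem \cite{Gromov86}, and a product of circles is an embedded Lagrangian torus. A homothety makes these maps strictly short.

\begin{coro}\label{cor}
Let $\alpha<2/3$. Every closed oriented Riemannian surface has a $C^{1,\alpha}$ isometric Lagrangian immersion in $\C^2$. Every Riemannian $2$-torus has such an embedding.
\end{coro}

\para{The Gauss map} Let $f$ be a $C^1$ Lagrangian immersion of an oriented surface, and $(e_1,e_2)$ a positive $f^*h$-orthonormal frame. The point
\[
\nu_f=[\,df(e_1)+i\,df(e_2)\,]\in\CP
\]
does not depend on the frame. It is the component of the Gauss map that complements the Maslov map. Let $\varpi$ be the Fubini--Study form of total area $2\pi$, and $K_g$ the Gauss curvature of $g$.

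\begin{thm}\label{th2}
Let $f:(M,g)\to\C^2$ be an isometric Lagrangian immersion of class $C^{1,\alpha}$, with $\alpha>2/3$. Let $V$ be open and relatively compact in a coordinate disc, and let $u\in C_c^\infty(\CP\setminus\nu_f(\partial V))$. Then
\begin{equation}\label{egregium}
\int_V u(\nu_f)\,K_g\,dA=\int_{\CP}u\,\deg(\nu_f,V,\cdot)\,\varpi .
\end{equation}
\end{thm}

\para{Application: the threshold} Let $\Lcal$ be the space of $C^1$ isometric Lagrangian immersions $(M,g)\to\C^2$, with the $C^1$ topology. Let $\Lcal^\alpha$ be the subset of those of class $C^{1,\alpha}$.

\begin{thm}\label{th3}
Let $(M,g)$ be any closed oriented Riemannian surface.
\begin{enumerate}
\item If $\alpha<2/3$, then $\Lcal^\alpha$ is dense in $\Lcal$. In fact, the elements of $\Lcal^\alpha$ that violate \eqref{egregium} are dense.
\item If $\alpha>2/3$, then $\Lcal^\alpha$ is nowhere dense in $\Lcal$, and Theorem~\ref{th1} is false for $(M,g)$.
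\end{enumerate}
\end{thm}

The obstruction in Point 2 concerns approximation with the estimate on the differential. We do not decide whether mere $C^0$ approximation, with uncontrolled tangent planes, is possible above $2/3$. We also leave open the endpoint $\alpha=2/3$, and we make no claim about surfaces of $\R^3$.

\para{Borrowed ideas} The smoothing step and the proof of Theorem~\ref{th2} follow Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. Removing oscillating errors by integration by parts is due to Cao, Hirsch and Inauen \cite{CHI}, and absorbing an error into an amplitude to K\"all\'en \cite{Kallen}. Staggered frequencies and the passage through a quadratic model appear in the work of Inauen and Lewicka; see \cite{Lewicka,IL}. Defects that degenerate along a singular set are used in \cite{CS}. For H\"older maps into the Heisenberg group, which carry no isometric constraint, the exponent $2/3$ was shown to be critical by Z\"ust \cite{Zust} and by Wenger and Young \cite{WY}. The new ingredient is the process of Section~\ref{sec:alt}, and in particular the second order error in Lemma~\ref{wave}.

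\section{Lagrangian corrugations}\label{sec:corr}

In this section $(M,g)$ is closed, of any dimension $m$, and the frequencies are not quantified.

\para{The pattern} Put $R(b)=\int_0^1(1+b^2\cos^22\pi t)^{1/2}dt$. The relation $R(b)^2=1+y^2$ defines an odd diffeomorphism $y\mapsto b(y)$ of $\R$, with $|b(y)|$ comparable to $|y|$. Let $T(b,\cdot)$ be the inverse of
\[
t\longmapsto R(b)^{-1}\int_0^t(1+b^2\cos^22\pi t')^{1/2}dt'.
\]
Then $T(b,t)-t$ is $1$-periodic in $t$, and it vanishes if $b=0$ or $t\in\mathbb Z$. Moreover
\begin{equation}\label{arc}
\partial_tT\,(1+ib\cos2\pi T)=R(b)e^{i\vartheta},\qquad \vartheta=\arctan(b\cos2\pi T).
\end{equation}
This loop runs along an arc of circle, and it stays within $C|b|$ of $1$.

\begin{lemme}\label{corr}
Let $f:M\to\C^m$ be a smooth Lagrangian immersion, $\varphi:U\to\R$ a submersion on an open set, and $A\in C_c^\infty(U)$. For large $N$ there is a smooth Lagrangian immersion $f_N$, with the same Liouville class and embedded if $f$ is, such that up to errors $O(1/N)$
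\[
f_N=f,\qquad f_N^*h=f^*h+A^2d\varphi^2,\qquad |df_N-df|\le C|A|\,|d\varphi| .
\]
More precisely, let $e=\nabla\varphi/|\nabla\varphi|$ and $b=b(A|\nabla\varphi|)$, both computed with $f^*h$. Up to $O(1/N)$, we have $df_N=df$ on $\ker d\varphi$ and $df_N(e)=R(b)e^{i\vartheta}df(e)$, with $\vartheta=\vartheta(b,N\varphi)$.
\end{lemme}

\begin{proof}
Identify $TM$ and $T^*M$ by $f^*h$. By Weinstein's theorem \cite{Weinstein}, $f$ extends to an immersion $\Theta$ of a neighborhood of the zero section that pulls $\omega$ back to the canonical form, up to sign. It is an embedding if $f$ is. Moser's argument provides such a $\Theta$ with $\Theta(x,v)=f(x)+Jdf(v)+O(|v|^2)$. Set
\[
\psi=-\frac{b\cos(2\pi N\varphi)}{(2\pi N|\nabla\varphi|)^2},\qquad
\Phi(x)=\exp_x\Big(\frac{T(b,N\varphi)-N\varphi}{N|\nabla\varphi|}\,e\Big),\qquad f_N=\Theta\circ\nabla\psi\circ\Phi .
\]
Up to $O(1/N)$ we have $\nabla\psi=0$ and $\nabla^2\psi=b\cos(2\pi N\varphi)\,e\otimes e$, as well as $N\varphi\circ\Phi=T(b,N\varphi)$ and $d\Phi=\mathrm{Id}+(\partial_tT-1)\,e\otimes e$. So $\Phi$ is a diffeomorphism homotopic to the identity, and $f_N$ parametrizes the image under $\Theta$ of the graph of an exact form. The expression of $df_N$ follows from \eqref{arc}. Since $f$ is Lagrangian, the complex line through $df(e)$ is orthogonal to $df(\ker d\varphi)$. This gives the formula for $f_N^*h$.
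\end{proof}

\begin{lemme}\label{nash}
Let $f$ be as above, let $g'$ be a metric with $g'>f^*h$, and let $\eta>0$. There is a smooth Lagrangian immersion $f'$, with the same Liouville class and embedded if $f$ is, such that
\[
\|f'-f\|\le\eta,\qquad\|f'^*h-g'\|\le\eta,\qquad\|df'-df\|\le C(m)\|g'-f^*h\|^{1/2}.
\]
\end{lemme}

\begin{proof}
We may assume $\eta\le\|g'-f^*h\|$. Cover $M$, with multiplicity at most $m+1$, by charts $U_k$ so small that $g'-f^*h$ is within $\eta/2$ of $\sum_{i=1}^m d\varphi_{k,i}^2$ on $U_k$, for suitable coordinates $\varphi_{k,i}$. Choose $\chi_k\in C_c^\infty(U_k)$ with $\sum\chi_k^2=1$. Apply Lemma~\ref{corr} to each pair $(\varphi_{k,i},\chi_k)$ in turn. At most $m(m+1)$ corrugations are active at any point.
\end{proof}

\begin{lemme}\label{approx}
Every $C^1$ Lagrangian immersion $f:M\to\C^m$ is a $C^1$ limit of smooth Lagrangian immersions.
\end{lemme}

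\begin{proof}
Cover $M$ by finitely many discs $U'\Subset U$ such that, in suitable unitary coordinates, $f=(G,\nabla\varphi\circ G)$ on $U$. Here $G$ is a $C^1$ diffeomorphism onto an open set of $\R^m$ and $\varphi$ is $C^2$. After shrinking $U$ slightly, such a representation persists for $C^1$-close Lagrangian maps. Replace $G$ by $G+\theta(G_t-G)$ and $\varphi$ by $\varphi+\theta'(\varphi_t-\varphi)$. The index $t$ denotes mollification, and $\theta,\theta'$ are cutoffs in $U$ and $G(U)$, equal to $1$ near $\overline{U'}$ and $G(\overline{U'})$. For small $t$ the new map is Lagrangian and $C^1$-close to $f$. It is smooth near $\overline{U'}$, and near any given compact set around which $f$ was smooth. Treat the discs one after the other.
\end{proof}

\section{The alternating corrugation process}\label{sec:alt}

\subsection{The quadratic model}

\para{Setting} Fix $a\in\,]\frac12,\frac23[$ and an integer $n\ge1$, and put $\gamma=2-3a>0$. Let $\sigma$ be large and $\varepsilon$ small. Let $\Omega$ be an open subset of a Riemannian surface. On the $3$-neighborhood of $\Omega$, we assume that the injectivity radius is at least $3$ and that an orthonormal frame $(e_1,e_2)$ is given. We assume that the curvature, the tensors $\nabla e_i$ and their derivatives are $O(\varepsilon)$ there. We write $\partial_i$ for the derivative along $e_i$, and all components refer to this frame.

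The construction has a number of steps depending on $n$, and each step loses a bounded number of derivatives. So we control the data up to an order $m_0=m_0(n)$, large enough for four derivatives to remain at the end. ``With derivatives'' refers to the orders that remain. Constants in $\lesssim$ and $O(\cdot)$, and exponents in $\sigma^C$, may depend on $a$, $n$ and the constants of the hypotheses, but not on $\sigma$ or $\varepsilon$.

A function is \emph{negligible} if it is $O(\varepsilon\sigma^C)$ with derivatives. We assume $\varepsilon\le\sigma^{-C_1}$, with $C_1$ large compared with the finitely many exponents that occur. Write
\[
u\in\Ocal(A;\mu_1,\mu_2)\quad\text{if}\quad|\partial_1^i\partial_2^ju|\lesssim A\mu_1^i\mu_2^j .
\]
We always have $\sigma^{-C}\le A\le\sigma^C$ and $1\le\mu_i\le\sigma^C$. Hence negligible functions belong to all these classes. The commutator $[\partial_1,\partial_2]$ only produces negligible terms. \emph{All identities in this section are understood modulo negligible terms.}

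\para{The operator} Given a symmetric $3$-tensor $B$, a function $\psi$ and a vector field $w$, put
\[
Q_B(\psi,w)_{ij}=\sum_k\partial_i\partial_k\psi\,\partial_j\partial_k\psi-2\sum_kB_{ijk}\partial_k\psi+\partial_iw_j+\partial_jw_i .
\]
This will be the leading change of the metric when $Jdf(\nabla\psi)+df(w)$ is added to a Lagrangian map $f$ with second fundamental form $B$. The Leibniz rule gives
\begin{equation}\label{compose}
Q_B(\psi+\psi',\,w+w'-\nabla^2\psi\,\nabla\psi')=Q_B(\psi,w)+Q_{B+\nabla^3\psi}(\psi',w').
\end{equation}

\subsection{One corrugation}

The frame in the next lemma may be any constant orthogonal transform of the given one. The corrugation oscillates mainly along $e_2$.

\begin{lemme}\label{wave}
Let $s\in\{\sigma,\sigma^2\}$, $\mu\ge s$ and $A\mu\le H\le sA\mu$. Define the slow and the fast classes
\[
[\,\cdot\,]=\Ocal(\,\cdot\,;\mu,\mu/s),\qquad\fast{\,\cdot\,}=\Ocal(\,\cdot\,;\mu,\mu s).
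\]
Assume that $B_{111},B_{222}\in[H]$ and $B_{112},B_{122}\in[H/s]$. Let $t\in[A^2]$ satisfy $t\gtrsim A^2$, and let $t'\in[A^2s^{-1}\sigma^{-\gamma}]$. Then there are $\psi\in\fast{A(\mu s)^{-2}}$ and a vector field $w$, which is $O(\sigma^C)$ with derivatives, such that $Q=Q_B(\psi,w)$ satisfies
\[
Q_{22}-t\in\fast{A^2s^{-4}},\qquad Q_{12}-t'\in\fast{A^2s^{-3}},\qquad Q_{11}\in\fast{AH\mu^{-1}s^{-2}}.
\]
\end{lemme}

\begin{proof}
\textbf{The phases.--} Cover $\Omega$ by the balls $U_k$ of radius $2$ centered at the points of a maximal $1$-separated subset. Choose $\chi_k\in C_c^\infty(U_k)$, with bounded derivatives, such that $\sum\chi_k^2=1$ on $\Omega$. Normal coordinates $x^k$ on $U_k$, adapted to the frame at the center, satisfy $\partial_ix^k_j=\delta_{ij}$. Each ball meets a bounded number of others. We can therefore attach to the indices $\iota=(k,\pm)$ bounded positive integers $N_\iota$, such that distinct indices whose balls meet get distinct integers. For a function $\tilde t\in t+[A^2s^{-2}]$ to be chosen, set
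\[
\Phi_\iota=N_\iota\mu\,(s\,x^k_2\pm x^k_1),\qquad A_\iota=\chi_k(\tilde t\pm st')^{1/2},\qquad
\psi=\sum_\iota\frac{A_\iota}{(N_\iota\mu s)^2}\cos\Phi_\iota .
\]
Since $|st'|\lesssim A^2\sigma^{-\gamma}$, we have $A_\iota\in[A]$ and $\psi\in\fast{A(\mu s)^{-2}}$. Write
\[
\partial_i\partial_j\psi=\sum_\iota\big(C^\iota_{ij}\cos\Phi_\iota+S^\iota_{ij}\sin\Phi_\iota\big).
\]
Direct differentiation gives
\begin{equation}\label{CS}
\begin{array}{lll}
C^\iota_{22}\in-A_\iota+[As^{-4}],\quad&C^\iota_{12}\in\mp A_\iota/s+[As^{-3}],\quad&C^\iota_{11}\in[As^{-2}],\\[1mm]
S^\iota_{22}\in[As^{-2}],&S^\iota_{12}\in[As^{-1}],&S^\iota_{11}\in[As^{-2}].
\end{array}
\end{equation}

\textbf{The mean part.--} The non-oscillating part of $Q_B(\psi,0)$ is the matrix $\overline Q=\frac12\sum_\iota\big((C^\iota)^2+(S^\iota)^2\big)$. We have $\frac12\sum A_\iota^2=\tilde t$ and $\frac12\sum\pm A_\iota^2/s=t'$. So \eqref{CS} yields
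\[
\overline Q_{22}\in\tilde t+\mathfrak e(\tilde t)+[A^2s^{-4}],\qquad\overline Q_{12}\in t'+[A^2s^{-3}],\qquad\overline Q_{11}\in[A^2s^{-2}],
\]
where $\mathfrak e(\tilde t)=\frac12\sum_\iota\big((C^\iota_{12})^2+(S^\iota_{12})^2\big)\in[A^2s^{-2}]$. We choose $\tilde t=t-\mathfrak e(t)$. Passing from $t$ to $\tilde t$ changes $A_\iota$ by an element of $[As^{-2}]$. It thus changes $C^\iota_{12}$ and $S^\iota_{12}$ by elements of $[As^{-3}]$, and $\mathfrak e$ by an element of $[A^2s^{-4}]$. Hence $\overline Q_{22}\in t+[A^2s^{-4}]$.

\textbf{The oscillating part.--} The rest of $Q_B(\psi,0)$ is a sum, with boundedly many terms at each point, of expressions $\mathrm{Re}(ce^{i\Phi})$. The phase $\Phi$ is one of $\Phi_\iota$, $2\Phi_\iota$ or $\Phi_\iota\pm\Phi_{\iota'}$ with $\iota\ne\iota'$. Thus $\partial_2\Phi=N\mu s$ for a nonzero integer $N$, and $\partial_1\Phi$ is a constant of size $O(\mu)$. By \eqref{CS}, the coefficients coming from $(\nabla^2\psi)^2$ lie in
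\[
[A^2],\qquad[A^2s^{-1}],\qquad[A^2s^{-2}]
\]
for the entries $22$, $12$, $11$ respectively. The coefficients of $\partial_2\psi$ lie in $[A/(\mu s)]$, and those of $\partial_1\psi$ in $[A/(\mu s^2)]$. The hypothesis on $B$ then puts the coefficients coming from $\sum_kB_{ijk}\partial_k\psi$ in
\[
[AH\mu^{-1}s^{-1}],\qquad[AH\mu^{-1}s^{-2}],\qquad[AH\mu^{-1}s^{-2}].
\]
Since $A\mu\le H\le sA\mu$, the total coefficients lie in $[A^2]$, $[A^2s^{-1}]$ and $[AH\mu^{-1}s^{-2}]$.

For $c\in[D]$, the function $c'=c/(iN\mu s)-\partial_2c/(iN\mu s)^2$ lies in $[D/(\mu s)]$. Its support is contained in that of $c$, and
\[
\partial_2(c'e^{i\Phi})-ce^{i\Phi}\in\fast{Ds^{-4}}.
\]
We use this first to choose $w_2$, so that $2\partial_2w_2$ cancels the oscillating part of the entry $22$ up to $\fast{A^2s^{-4}}$. The term $\partial_1w_2$, which is added to the entry $12$, has the same phases and has coefficients in $[A^2s^{-1}]$. Next we choose $w_1$, so that $\partial_2w_1$ cancels all the oscillating terms of the entry $12$ up to $\fast{A^2s^{-5}}$. Its coefficients lie in $[A^2/(\mu s^2)]$. So the term $2\partial_1w_1$, which is added to the entry $11$, lies in $\fast{A^2s^{-2}}$.
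\end{proof}

\subsection{Alternating the two directions}

\begin{prop}\label{model}
For each $C_0\ge1$ there is an integer $L$, independent of $a$ and $n$, with the following property. Let $B$ and $T$ be symmetric tensors of orders $3$ and $2$ on $\Omega$, both $O(1)$ with derivatives, such that $\frac15\mathrm{Id}\le T\le10C_0\,\mathrm{Id}$. Then there are $\psi$ and $w$, both $O(\sigma^C)$ with derivatives, such that
\[
|Q_B(\psi,w)-T|\lesssim\sigma^{-2an-1},\qquad|\nabla\psi|\lesssim\sigma^{-1},\qquad|\nabla^2\psi|\lesssim1,\qquad|\nabla^3\psi|\lesssim\sigma^{(1-a)n+L}.
\]
\end{prop}

\begin{proof}
Put $A_j=\sigma^{-aj}$. Let $\zeta_j$ be the covector dual to $e_1$ if $j$ is odd, and to $e_2$ if $j$ is even. The part of $T$ reserved for the corrugations $j,\dots,n$ is
\[
R_j=\sum_{k=j}^nA_k^2\,\zeta_k^2,\qquad R_{n+1}=0 .
\]
We add corrugations one at a time by means of \eqref{compose}. At each moment, $(\psi,w)$ denotes the pair built so far, and $B'=B+\nabla^3\psi$.

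\textbf{Initialization.--} Choose unit covectors $\xi_1,\dots,\xi_{k_0}$ such that the compact set of matrices between $\frac16\mathrm{Id}$ and $10C_0\mathrm{Id}$ lies in the interior of the cone spanned by the $\xi_k^2$. Near each such matrix there is an affine choice of positive coefficients, and a partition of unity makes this choice global. Thus $T-R_1=\sum t_k\xi_k^2$, where $t_k\gtrsim1$ is $O(1)$ with derivatives.

For $k=1,\dots,k_0$, apply Lemma~\ref{wave} to $B'$ in a frame whose second vector is dual to $\xi_k$, with
\[
s=\sigma^2,\qquad A=1,\qquad H=\mu=\sigma^{4k-2},\qquad t=t_k,\qquad t'=0 .
\]
This is allowed because $B'\in\Ocal(\sigma^{4k-4};\sigma^{4k-4},\sigma^{4k-4})$ before the $k$-th application, by induction. Put $L=4k_0+1$ and $\mu_j=\sigma^{L+j}$. After these steps,
\begin{equation}\label{init}
T-R_1-Q_B(\psi,w)\in\Ocal(\sigma^{-4};\mu_{-1},\mu_{-1}),\qquad B'\in\Ocal(\mu_{-1};\mu_{-1},\mu_{-1}).
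\end{equation}

\textbf{The induction.--} Before the $j$-th alternating corrugation, label the frame so that $e_2$ is dual to $\zeta_j$. Put
\[
E=T-R_j-Q_B(\psi,w),\qquad H_j=A_{j-1}\mu_{j-1},\qquad[\,\cdot\,]=\Ocal(\,\cdot\,;\mu_{j-1},\mu_{j-2}).
\]
We claim that, for $1\le j\le n+1$,
\begin{equation}\label{invariant}
\begin{gathered}
E_{22}\in[A_j^2\sigma^{-\gamma}],\qquad E_{12}\in[A_j^2\sigma^{-1-\gamma}],\qquad E_{11}\in[A_{j+1}^2\sigma^{-\gamma}],\\
B'_{111},B'_{222}\in[H_j],\qquad B'_{112},B'_{122}\in[H_j/\sigma].
\end{gathered}
\end{equation}
For $j=1$ this follows from \eqref{init}. Assume it for some $j\le n$, and apply Lemma~\ref{wave} to $B'$ with
\[
s=\sigma,\qquad\mu=\mu_{j-1},\qquad A=A_j,\qquad H=H_j,\qquad t=A_j^2+E_{22},\qquad t'=E_{12}.
\]
The entries $22$ and $12$ of the new error lie in $\fast{A_j^2\sigma^{-4}}$ and $\fast{A_j^2\sigma^{-3}}$. Its entry $11$ differs from $E_{11}$ by an element of $\fast{A_jA_{j-1}\sigma^{-2}}$. Now
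\[
A_j^2\sigma^{-4}\le A_{j+2}^2\sigma^{-\gamma},\qquad A_j^2\sigma^{-3}\le A_{j+1}^2\sigma^{-1-\gamma},\qquad A_jA_{j-1}\sigma^{-2}=A_{j+1}^2\sigma^{-\gamma}.
\]
The derivative $\partial_2^3$ of the new potential lies in $\fast{H_{j+1}}$, and its other third derivatives lie in $\fast{H_{j+1}/\sigma}$. Also $H_j\le H_{j+1}$. When the labels $1$ and $2$ are exchanged, the fast class of step $j$ becomes the slow class of step $j+1$. This proves \eqref{invariant} for $j+1$.

For $j=n+1$ we get $|E|\lesssim A_{n+1}^2\sigma^{-\gamma}\le\sigma^{-2an-1}$. The bounds on $\psi$ follow by summing those of Lemma~\ref{wave}. The largest third derivative is $O(A_n\mu_n)$.
\end{proof}

\section{Proof of Theorem~\ref{th1}}

\subsection{The initial map}

A global frame exists only on the complement of a point $P\in M$. We therefore begin by making the defect vanish quadratically at $P$. Put $r=\mathrm{dist}(P,\cdot)$. Fix an orthonormal frame on $M\setminus\{P\}$ whose $k$-th derivatives are $O(r^{-k})$. Fix also a smooth nondecreasing function $\kappa$ with $\kappa(t)=t^2$ on $[0,\frac12]$ and $\kappa=1$ on $[1,\infty[$.

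\begin{lemme}\label{prepare}
There are absolute constants $C,C_0$ with the following property. For every small enough $\delta_0>0$, there are $r_*>0$ and a smooth Lagrangian immersion $F$, with the Liouville class of $f_0$ and embedded if $f_0$ is, such that $\|F-f_0\|\le\epsilon/2$, $\|dF-df_0\|\le C\|\Delta(f_0)\|^{1/2}$ and
\[
d_0\,g\le\Delta(F)\le C_0d_0\,g,\qquad\text{where }d_0=\delta_0\,\kappa(r/r_*).
\]
\end{lemme}

\begin{proof}
Lemma~\ref{nash} gives a map $f$ with $\|f^*h-(1-\delta_0)^2g\|\le\delta_0^2$. Let $I=(1-\delta_0)^{-1}\mathrm{Id}+O(\delta_0^2)$ be a linear isometry from $(T_PM,g)$ to $(T_PM,f^*h)$. In $g$-normal coordinates $x$ at $P$, put
\[
\Phi_1(x)=\exp_P^{f^*h}\big((1-\delta_0\kappa(|x|/r_*))\,Ix\big).
\]
In normal coordinates, both metrics are Euclidean up to $O(r^2)$. The radial map $x\mapsto(1-\delta_0\kappa)x$ has principal stretches $1-\delta_0\kappa$ and $1-\delta_0(\kappa+t\kappa')$, where $t=r/r_*$, and $0\le t\kappa'\le C\kappa$. For small $r_*$ the terms $O(r^2)$ are small compared with $d_0$. So $f\circ\Phi_1$ satisfies the required inequalities on $\{r\le r_*\}$.

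On $\{r_*\le r\le2r_*\}$, and for small $r_*$, we have $|\Phi_1-x|\le C\delta_0^2r_*$ and $|d\Phi_1-\mathrm{Id}|\le C\delta_0^2$. Interpolate on this annulus between $\Phi_1$ and the identity. We obtain a diffeomorphism $\Phi$ with $\Delta(f\circ\Phi)=2\delta_0g+O(\delta_0^2)$ on $\{r\ge r_*\}$. Take $F=f\circ\Phi$.
\end{proof}

\subsection{The iteration}

\para{Parameters} Let $L$ be the integer that Proposition~\ref{model} associates with $C_0$. Choose $a\in\,]\max(\alpha,\frac12),\frac23[$, and then $n$ such that $\alpha(n+L+2)<an$. Let $\tau>0$ be so small that $b=1+2an\tau$ satisfies
\begin{equation}\label{param}
b\le\tfrac{11}{10},\qquad\alpha\,b\,(n+L+2)<an .
\end{equation}
Define
\[
\sigma_q=\delta_q^{-\tau},\qquad\delta_{q+1}=\sigma_q^{-2an}\delta_q=\delta_q^b,\qquad\lambda_{q+1}=\sigma_q^{n+L+2}\lambda_q,\qquad d_q=\min(d_0,\delta_q).
\]
Finitely many powers $\sigma_q^C$ occur below, with $C$ independent of $\tau$. We take $\tau$ so small that all of them are at most $\delta_q^{-1/100}$. Next we take $\delta_0$ small, so that $\sigma_0$ exceeds the implicit constants as needed, and we let $F$ be given by Lemma~\ref{prepare}. After a translation, $|F|\le\mathrm{diam}\,M$.

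Let $\Gamma\ge1/r_*$ be a bound for the derivatives of $F$, $F^*h$ and $F^*\Lambda$ up to order $m_0+10$. Finally, choose any $\lambda_0\ge\Gamma\delta_0^{-3/4}$. Since $\frac32a<1$, it follows that
\begin{equation}\label{lambda}
\lambda_q\ge\Gamma\delta_q^{-3/4}\qquad\text{for all }q .
\end{equation}
From now on, the implicit constants depend only on $(M,g)$, $a$ and $n$.

\para{The Lagrangian defect} The intermediate maps will be only approximately Lagrangian. For $f:M\to\C^2$ and $z:M\to\R$, put
\[
\beta(f,z)=f^*\Lambda-F^*\Lambda-dz,\qquad\text{so that }d\beta=f^*\omega .
\]
For any $Y:M\to\C^2$ and $k:M\to\R$ we have
\begin{equation}\label{beta}
\beta\big(f+Y,\,z+\tfrac12\omega(f,Y)+k\big)=\beta(f,z)+\omega(Y,df)+\tfrac12\omega(Y,dY)-dk .
\end{equation}
Note also that $\omega(Jdf(X),df)=-f^*h(X,\cdot)$.

\begin{prop}\label{iteration}
There are smooth pairs $(f_q,z_q)$, $q\ge0$, starting from $(F,0)$, such that
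\begin{itemize}
\item[$(H_1)$] $(f_q,z_q)=(F,0)$ on $\{d_0\le\delta_q\}$,
\item[$(H_2)$] $\frac12d_q\,g\le\Delta(f_q)\le4C_0d_q\,g$,
\item[$(H_3)$] $|\nabla d(f_q-F)|\le\delta_q^{1/2}\lambda_q$ and $|\beta(f_q,z_q)|\le\delta_q/\lambda_q$,
\item[$(H_4)$] $|f_{q+1}-f_q|\lesssim\delta_q^{1/2}/\lambda_q$ and $|df_{q+1}-df_q|\lesssim\delta_q^{1/2}$.
\end{itemize}
\end{prop}

In this proposition the sequence starts from $F$, and no longer from the map $f_0$ of the theorem. The pair $(F,0)$ satisfies $(H_1)$--$(H_3)$, and the next two subsections give the inductive step. We drop the index $q$, and we mark the index $q+1$ with a prime. By $(H_4)$ we may assume that $|f-F|\le1$. Put
\[
\ell=\frac1{\sigma\lambda},\qquad\eta=\frac{\delta^{1/2}}\sigma,\qquad\Omega=\{d_0>\tfrac32\delta'\},\qquad\rho^{-2}=d_0^{-1}+\delta^{-1}.
\]
Then $\frac12d_q\le\rho^2\le d_q$. On $\Omega$ we have $r\gtrsim r_*\delta'^{1/2}$. So \eqref{param} and \eqref{lambda} give
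\begin{equation}\label{slow}
\Gamma\ell\le\delta^{3/4},\qquad\text{and, on }\Omega,\qquad\ell/r\lesssim\delta^{1/5},\quad\rho^2\gtrsim\delta^{11/10}.
\end{equation}
We write $u=O_\ell(A)$ if $|\nabla^ku|\lesssim A\ell^{-k}$ for all the orders $k$ in use.

\subsection{Smoothing}

\begin{lemme}\label{smooth}
There is a smooth pair $(\bar f,\bar z)$, equal to $(F,0)$ on $\{d_0\le\delta/2\}$, such that
\begin{gather*}
|\bar f-f|\lesssim\eta\ell,\qquad|d\bar f-df|\lesssim\eta,\qquad\tfrac14d_q\,g\le\Delta(\bar f)\le5C_0d_q\,g,\\
\nabla d\bar f=O_\ell(\eta/\ell),\qquad\beta(\bar f,\bar z)=O_\ell(\eta^3\ell).
\end{gather*}
On $\Omega$, moreover, $\Delta(\bar f)=O_\ell(\rho^2)$ and $\nabla d\bar f=O_\ell(\rho/\ell)$.
\end{lemme}

\begin{proof}
We have $|df|\lesssim1$ and $|\nabla df|\lesssim\eta/\ell$. Let $\varrho$ be a radial mollifier of width $\ell$. In each chart $k$ of a fixed finite atlas, put
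\[
f^k=F+\varrho*(f-F),\qquad z^k=\varrho*z .
\]
We use the commutator estimate $\varrho*(uv)-(\varrho*u)(\varrho*v)=O_\ell(\ell^2\|\nabla u\|\|\nabla v\|)$ of \cite{CDS}. Mollification changes $F$, $g$, $F^*\Lambda$ and their derivatives by $O(\Gamma\ell^2)$. Hence
\[
\nabla df^k=O_\ell(\eta/\ell),\qquad\Delta(f^k)=\varrho*\Delta(f)+O_\ell(\eta^2),\qquad\beta(f^k,z^k)=\varrho*\beta+O_\ell(\eta\ell)=O_\ell(\eta\ell).
\]
On balls of radius $O(\ell)$, the map $f$ is within $O(\eta\ell)$ of an affine map. The same holds for $z$, because $dz$ is the sum of an $O(\eta/\ell)$-Lipschitz form and of $-\beta$. On the overlap of two charts we thus have $f^k-f^l=O_\ell(\eta\ell)$ and $z^k-z^l=O_\ell(\eta\ell)$.

Let $(f_*,z_*)=\sum\theta_k(f^k,z^k)$, for a fixed partition of unity $(\theta_k)$. Both $\Delta$ and $\beta$ are quadratic in the pair. So their values on $(f_*,z_*)$ differ from the convex combinations of their values by terms of two kinds: terms quadratic in the differences above, and terms containing such a difference multiplied by some $d\theta_k$. Since $\ell\le\eta$, we get
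\[
\nabla df_*=O_\ell(\eta/\ell),\qquad\Delta(f_*)=\sum\theta_k\,\varrho*\Delta(f)+O_\ell(\eta^2),\qquad\beta_*:=\beta(f_*,z_*)=O_\ell(\eta\ell).
\]
In particular $f_*^*\omega=O_\ell(\eta)$. By $(H_1)$ and \eqref{slow}, $(f_*,z_*)=(F,0)$ on $\{d_0\le\delta/2\}$.

Let $X$ be the vector field dual to $\beta_*$ for $f_*^*h$. Put $Y=Jdf_*(X)$, $\bar f=f_*+Y$ and $\bar z=z_*+\frac12\omega(f_*,Y)$. By \eqref{beta},
\[
2\beta(\bar f,\bar z)=\omega(Y,dY)=f_*^*\omega(X,\nabla X)+\omega\big(df_*(X),\nabla df_*(X,\cdot)\big)=O_\ell(\eta^3\ell).
\]
The term $\langle df_*,dY\rangle$ is bounded by $|f_*^*\omega||\nabla X|+|\nabla df_*||X|$, and likewise for its derivatives. So adding $Y$ changes the metric by $O_\ell(\eta^2)$.

On $\{d_0\ge\delta/4\}$, the functions $d_q$ and $\rho^2$ are comparable to $\delta$, and $\eta^2=\delta\sigma^{-2}$. Also $d_q$ has small relative variation on balls of radius $O(\ell)$. There, the claims follow from $(H_2)$. On $\{d_0<\delta/2\}$ we have $\bar f=F$. In the part of this set that lies in $\Omega$, \eqref{slow} gives $\Gamma\lesssim\rho/\ell$ and $\Gamma\lesssim\rho^2/\ell^2$. These inequalities give all the bounds except the one on $\nabla\Delta(F)$. That bound follows by interpolation between $|\Delta(F)|\lesssim\rho^2$ and $|\nabla^2\Delta(F)|\le\Gamma$, on balls of radius $\ell$.
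\end{proof}

\subsection{Corrugating}

In this subsection we multiply all lengths by $1/\ell$, in $M$ and in $\C^2$, and we keep the same notation. By \eqref{slow}, the set $\Omega$ and the frame fit the setting of Section~\ref{sec:alt}, with $\varepsilon=\delta^{1/5}$. On $\Omega$, with derivatives,
\begin{equation}\label{scaled}
\Delta(\bar f)=O(\rho^2),\qquad\nabla d\bar f=O(\rho),\qquad\bar f^*\omega=O(\delta^{3/2}).
\end{equation}
Let $\chi$ be a smooth function of $d_0/\delta'$ with values in $[0,1]$, equal to $0$ if $d_0\le2\delta'$ and to $1$ if $d_0\ge3\delta'$. The derivatives of $\chi$ and of $\log\rho$ are $O(\varepsilon)$ on $\Omega$. Put
\[
T=\rho^{-2}\big(\Delta(\bar f)-\delta'g\big),\qquad B_{ijk}=\rho^{-1}\langle\nabla d\bar f(e_i,e_j),Jd\bar f(e_k)\rangle .
\]
The failure of $B$ to be symmetric is measured by $\rho^{-1}\nabla(\bar f^*\omega)$, which is negligible. We replace $B$ by its symmetrization.

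We have $\frac15g\le T\le10C_0g$ on $\Omega$. Where $d_0\le\delta/2$, this follows from Lemma~\ref{prepare} and $\delta'<\frac23d_0$. Elsewhere it follows from Lemma~\ref{smooth} and $\delta'\ll\delta$. Let $(\psi,w)$ be given by Proposition~\ref{model}, and set
\[
X=\nabla(\chi\rho\psi),\qquad W=\chi^2\rho^2w,\qquad Y=Jd\bar f(X)+d\bar f(W),\qquad f'=\bar f+Y .
\]
The map $Y$ extends by zero outside $\Omega$. Let $z'$ be given by \eqref{beta}, with $k=-\chi\rho\psi$. Then $(H_1)$ holds at rank $q+1$.

\para{The metric} We have
\[
dY=Jd\bar f\,\nabla X+J\nabla d\bar f(X,\cdot)+d\bar f\,\nabla W+\nabla d\bar f(W,\cdot).
\]
Expand $f'^*h$ and use \eqref{scaled}. The term $\langle d\bar f,Jd\bar f\,\nabla X\rangle$ contains the factor $\bar f^*\omega$. This term, the terms of order three or more in $\rho$, and the terms in which $\chi$ or $\rho$ is differentiated are all equal to $\rho^2$ times a negligible function. What remains is
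\[
f'^*h-\bar f^*h=\rho^2\Big(\chi^2Q_B(\psi,w)-2\chi(1-\chi)B(\cdot,\cdot,\nabla\psi)+\text{negligible}\Big).
\]
We have $\rho^2\sigma^{-2an}\le\delta'$ everywhere, and $\rho^2\le3\delta'$ where $\chi<1$. Proposition~\ref{model} therefore gives
\[
\Delta(f')=(1-\chi^2)\Delta(\bar f)+\chi^2\delta'g+O(\delta'/\sigma).
\]
The error is supported in $\{d_0\ge2\delta'\}$, where $d_{q+1}=\delta'$. Where $\chi<1$, we have $\bar f=F$ and $d_0<3\delta'$. So the main term lies between $d_{q+1}g$ and $3C_0d_{q+1}g$ everywhere. This proves $(H_2)$.

\para{The remaining estimates} In \eqref{beta} we have
\[
\omega(Y,d\bar f)-dk=\Delta(\bar f)(X,\cdot)+\bar f^*\omega(W,\cdot).
\]
The only term of $\omega(Y,dY)$ that is not at least cubic in $\rho$ is $\bar f^*\omega(X,\nabla X)$. By \eqref{scaled}, all these terms are $O(\delta^{3/2}\sigma^C)$. Proposition~\ref{model} also gives
\[
|Y|+|dY|\lesssim\delta^{1/2},\qquad|\nabla dY|\lesssim\delta^{1/2}\sigma^{(1-a)n+L}.
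\]
We return to the original units and add the bounds of Lemma~\ref{smooth}. We obtain $(H_4)$, together with
\[
|\beta(f',z')|\lesssim\delta^{3/2}\sigma^C\ell\ll\delta'/\lambda',\qquad
|\nabla d(f'-F)|\lesssim\delta^{1/2}\sigma^{(1-a)n+L+1}\lambda=\delta'^{1/2}\lambda'/\sigma .
\]
This is $(H_3)$, and Proposition~\ref{iteration} is proved.\qed

\subsection{Convergence}

We have $\lambda_q=\lambda_0(\delta_0/\delta_q)^\theta$, with $\theta=(n+L+2)/(2an)$. Interpolating between $(H_3)$ and $(H_4)$ gives
\[
\|f_{q+1}-f_q\|_{C^{1,\alpha}}\lesssim\delta_q^{1/2}\lambda_{q+1}^\alpha\le\lambda_0^\alpha\,\delta_q^{1/2-\alpha b\theta}.
\]
The last exponent is positive by \eqref{param}. So $f_q$ converges in $C^{1,\alpha}$ to a map $f_\infty$, which is isometric by $(H_2)$. Since $\beta(f_q,z_q)\to0$ uniformly, $f_\infty^*\omega=0$, and $f_\infty^*\Lambda-F^*\Lambda$ is exact.

By $(H_4)$, $\|df_\infty-dF\|\lesssim\delta_0^{1/2}$ and $\|f_\infty-F\|\lesssim1/\lambda_0$. We may take $\delta_0$ as small, and then $\lambda_0$ as large, as we wish. With Lemma~\ref{prepare}, this gives the two estimates of the theorem.

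Suppose finally that $F$ is an embedding. The bound on $df_\infty-dF$ makes $f_\infty$ injective on all balls of some radius that depends on $F$ but not on $\lambda_0$. For large $\lambda_0$, the bound on $f_\infty-F$ separates the images of all the other pairs of points.\qed

\section{Proof of Theorem~\ref{th2}}

\para{A formula for unitary frames} Put $v_\pm=(1,\pm i)/\sqrt2$, and let $\dagger$ denote the conjugate transpose. The pullback of $\varpi$ to the unit sphere of $\C^2$ is $d\,\mathrm{Im}(\mathfrak s^\dagger d\mathfrak s)$. Let $U$ be a smooth map into $\mathrm U(2)$ and let $\mathfrak s=Uv_+$. Since $U^\dagger dU$ is skew-Hermitian,
\[
\mathrm{Im}(\mathfrak s^\dagger d\mathfrak s)=\mathrm{Re}(U^\dagger dU)_{12}+\tfrac12\,\mathrm{Im}\,\mathrm{tr}(U^\dagger dU).
\]
The last form is closed, being $\frac12d\arg\det U$. Hence
\begin{equation}\label{hopf}
[Uv_+]^*\varpi=d\,\mathrm{Re}(U^\dagger dU)_{12}.
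\end{equation}

\para{Mollification} We may assume $\alpha<1$. On the coordinate disc, take a smooth positive $g$-orthonormal frame $(e_1,e_2)$. Its connection form $\phi=g(e_1,\nabla e_2)$ satisfies $d\phi=K_g\,dA$. Let $f_\ell$ be the mollification of $f$ at scale $\ell$. Let $E_\ell$ be the complex matrix with columns $df_\ell(e_1)$ and $df_\ell(e_2)$, so that $dE_\ell=O(\ell^{\alpha-1})$.

Because $f$ is both isometric and Lagrangian, $(\partial_if)^\dagger\partial_jf=g_{ij}$ in coordinates. For $u,v\in C^\alpha$, the commutator estimate of \cite{CDS} reads $\|(uv)_\ell-u_\ell v_\ell\|_{C^k}\lesssim\ell^{2\alpha-k}$. So the matrix $G_\ell=E_\ell^\dagger E_\ell$ satisfies
\[
G_\ell=\mathrm{Id}+O(\ell^{2\alpha}),\qquad dG_\ell=O(\ell^{2\alpha-1}).
\]
In particular, the Christoffel symbols of $f_\ell^*h$ are within $O(\ell^{2\alpha-1})$ of those of $g$. The matrix $U_\ell=E_\ell G_\ell^{-1/2}$ is unitary, and $U_\ell^\dagger dU_\ell=E_\ell^\dagger dE_\ell+O(\ell^{2\alpha-1})$. Moreover $\mathrm{Re}(E_\ell^\dagger dE_\ell)_{12}=f_\ell^*h(e_1,\nabla^\ell e_2)$, where $\nabla^\ell$ is the connection of $f_\ell^*h$. By \eqref{hopf}, the map $\nu_\ell=[U_\ell v_+]$ therefore satisfies
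\[
\nu_\ell^*\varpi=K_g\,dA+d\phi_\ell,\qquad\phi_\ell=O(\ell^{2\alpha-1}),\qquad d\nu_\ell=O(\ell^{\alpha-1}).
\]

\para{Passing to the limit} The maps $\nu_\ell$ converge uniformly to $\nu_f$. For small $\ell$, the function $u(\nu_\ell)$ thus vanishes near $\partial V$, and $\nu_\ell$ has the same degree as $\nu_f$ over the support of $u$. Hence
\[
\int_{\CP}u\,\deg(\nu_f,V,\cdot)\,\varpi=\int_Vu(\nu_\ell)\,\nu_\ell^*\varpi=\int_Vu(\nu_\ell)K_g\,dA-\int_Vd\big(u(\nu_\ell)\big)\wedge\phi_\ell .
\]
The last integral is $O(\ell^{3\alpha-2})$, which tends to $0$.\qed

\section{Application: the threshold}

We prove Theorem~\ref{th3}. Let $\mathcal E\subset\Lcal$ be the set of maps that satisfy \eqref{egregium} for all admissible $V$ and $u$. This set is closed, because the degree is stable under uniform convergence. By Theorem~\ref{th2}, it contains $\Lcal^\alpha$ for every $\alpha>2/3$. The following lemma thus gives Point 1, as well as the nowhere density in Point 2.

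\begin{lemme}\label{violate}
If $\alpha<2/3$, then $\Lcal^\alpha\setminus\mathcal E$ is dense in $\Lcal$.
\end{lemme}

\begin{proof}
Let $f\in\Lcal$. We choose in turn a large absolute constant $p$, a small $\eta$, a small $r_*$ and a large $N$. By Lemma~\ref{approx} and a homothety, there is a smooth Lagrangian map $f_1$ with $\|f_1-f\|_{C^1}=O(\eta)$ and $f_1^*h=(1-\eta)g+O(\eta^2)$.

\textbf{Concentrating the defect.--} Take smooth functions $\zeta$ and $\zeta_1$, supported in $]\frac12,2[$, such that
\[
0\le\zeta\le1,\qquad\zeta=1\text{ near }1,\qquad0\le\zeta_1\le\tfrac1{10},\qquad\int\zeta_1=p\int\zeta^2\le\tfrac1{100}.
\]
Put $W(t)=\int_0^t(p\zeta^2-\zeta_1)$. In polar normal coordinates $(r,\theta)$ at a point $P$, let $\Phi$ be the diffeomorphism $r\mapsto r-\eta r_*W(t)$, where $t=r/r_*$. Then
\[
\Delta(f_1\circ\Phi)=\eta\Big(g+2W'dr^2+\frac{2W}t(g-dr^2)\Big)+O(\eta^2p^2)+o(1)\qquad(r_*\to0).
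\]
This equals $2\eta p\,\zeta^2dr^2$ plus a form lying between $\frac12\eta g$ and $2\eta g$.

Apply Lemma~\ref{corr} to $f_1\circ\Phi$, with $\varphi=r$ and $A=(2\eta p)^{1/2}\zeta(r/r_*)$. We get a map $f_2$ with $\frac13\eta g\le\Delta(f_2)\le3\eta g$. Theorem~\ref{th1} then gives $f_3\in\Lcal^\alpha$ with $\|df_3-df_2\|\le C\eta^{1/2}$, where $C$ does not depend on $p$. Altogether $\|f_3-f\|_{C^1}=O((\eta p)^{1/2})$.

\textbf{The winding of the Gauss map.--} Choose unitary coordinates in which $df_1(P)$ is within $O(\eta)$ of the inclusion $\R^2\subset\C^2$. Use on $\CP$ the affine coordinate $[v_++yv_-]\mapsto y$. Let $V=\{r<r_1\}$, where $Nr_1$ is an integer and $\zeta(r_1/r_*)=1$. The map $\nu_{f_3}$ sends $V$ into the disc $|y|\le1$.

Put $e=(\cos\theta,\sin\theta)$ and $e^\perp=(-\sin\theta,\cos\theta)$. By Lemma~\ref{corr}, the tangent plane of $f_2$ along $\partial V$ is spanned by $e^{i\vartheta}e$ and $e^\perp$, up to an error $O(\eta p)$. On this circle $\tan\vartheta=b$, so $\vartheta$ is comparable to $(\eta p)^{1/2}$. Since $e\pm ie^\perp=\sqrt2\,e^{\mp i\theta}v_\pm$, we find
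\[
\nu_{f_3}=i\tan(\vartheta/2)\,e^{2i\theta}+O(\eta p)+O(\eta^{1/2})\qquad\text{on }\partial V .
\]
For $p$ large and $\eta$ small, the first term dominates. So $\deg(\nu_{f_3},V,\cdot)=2$ on a disc $|y|\le c(\eta p)^{1/2}$, with $c>0$ independent of $r_*$ and $N$. Let $u$ be a fixed nonzero bump function $0\le u\le1$ supported in this disc. The right side of \eqref{egregium} is then a positive number independent of $r_*$, whereas the left side is $O(r_*^2)$. Thus $f_3\notin\mathcal E$ when $r_*$ is small. Letting $\eta\to0$ proves the lemma.
\end{proof}

It remains to see that Theorem~\ref{th1} fails for $\alpha>2/3$. Suppose that it held for $(M,g)$ and this $\alpha$, with any constant $C$. Applying it to the maps $f_1$ above, with $\eta\to0$, would show that $\Lcal^\alpha$ is dense in $\Lcal$. But $\Lcal$ is nonempty by Corollary~\ref{cor}, and $\Lcal^\alpha$ is nowhere dense in it.\qed

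\end{document}
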